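\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage{enumitem}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\divx}{\operatorname{div}_x}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\supp}{\operatorname{supp}}
\allowdisplaybreaks
\numberwithin{equation}{section}

\begin{document}

\title[Complete relaxation in an infinite channel]{Complete relaxation of two-fluid flows and flattening of temperature patches in an infinite channel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the viscous Boussinesq system without thermal diffusion, and the inhomogeneous Navier--Stokes system with gravity, in a horizontally infinite channel of dimension two or three. We prove that the rest state with a heavy layer below a light one attracts, in energy, every finite-energy weak solution whose density lies between the densities of the two layers. No smallness, symmetry or regularity is assumed. As a consequence, the perimeter of every heavy patch tends to infinity and its inradius tends to zero, so that in two dimensions its maximal curvature tends to infinity. We also show that the spreading laws $t^{1/5}$ and $t^{1/8}$ of Huppert are lower bounds for the diameter along a sequence of times, and that an arbitrarily large integrable disturbance of the interface levels out with a universal Gaussian profile.
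\end{abstract}

\maketitle

\section{Introduction and the main results}

This paper concerns a viscous incompressible fluid that carries a non-diffusing density and moves under gravity between two horizontal walls. The domain is
\[
\Omega=\R^n\times(0,1),\qquad n\in\{1,2\},
\]
with points $(x,y)$ and upward unit vector $e$. The velocity $u=(v,w)$ has horizontal part $v$ and vertical part $w$, and the equations are
\begin{equation}\label{system}
\begin{aligned}
\rho_t+u\cdot\nabla\rho&=0,\\
(mu)_t+\nabla\cdot(mu\otimes u)&=-\nabla p-\rho e+\nu\Delta u,\\
\nabla\cdot u=0,\qquad u|_{\partial\Omega}&=0,
\end{aligned}
\end{equation}
with a constant $\nu>0$. The choice $m=1$ gives the Boussinesq system without thermal diffusion. The choice $m=m_0+\rho$, with a constant $m_0\ge0$, gives the inhomogeneous Navier--Stokes system for the physical density $m$. Our aim is to show that two fluids governed by \eqref{system} always end up sorted by weight, however violently they are stirred at first, and to deduce that patches flatten.

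\subsection{Overview of the relaxation problem}
We begin with the earlier work that bears on this question.

\subsubsection{Global solutions}
Global regularity for the viscous non-diffusive Boussinesq system in the plane is due to Hou--Li \cite{HL} and Chae \cite{Ch}. For the inhomogeneous system, Lions \cite{Li} constructed global weak solutions with merely bounded density in two and three dimensions, and asked how a density patch evolves. Danchin--Mucha \cite{DM} showed that in two dimensions its regularity persists.

\subsubsection{Relaxation for large data}
Viscosity dissipates energy, so one expects the density to approach its stable rearrangement, with the heavier fluid underneath. Doering--Wu--Zhao--Zheng \cite{DWZZ} studied this question in bounded planar domains and proved that the velocity decays. For no-slip walls, Kukavica--Massatt--Ziane \cite{KMZ} and Ayd\i n--Kukavica--Ziane \cite{AKZ} proved that viscosity and buoyancy balance asymptotically. Ayd\i n--Jayanti \cite{AJ} gave a necessary and sufficient condition for convergence to a steady state, and Jiang--Wang \cite{JW} studied the corresponding question for the inhomogeneous system.

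These results do not show that the fluid becomes sorted, and there are two obstacles. The flow might stall in an unstable layering. It might also mix the fluids on finer and finer scales, and a very fine mixture separates arbitrarily slowly. In both cases a positive amount of available potential energy is never released. To our knowledge, these scenarios have not been excluded for general large data.

\subsubsection{Relaxation for small data}
Near a smooth stable stratification, convergence to the rearrangement was proved by Dalibard--Guillod--Leblond \cite{DGL} for the Stokes-transport system and by Park \cite{P2} for the Boussinesq system. For a sharp interface, decay to the flat state goes back to Beale--Nishida \cite{BN} in the presence of surface tension. Without surface tension we mention Guo--Tice \cite{GT} for an infinite layer, Wang--Tice--Kim \cite{WTK} for two periodic layers, and Gancedo--Granero-Belinch\'on--Salguero \cite{GGS} for Stokes flow. In these decay results the interface is a small, regular graph.

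\subsubsection{Temperature patch problem}
If the density is initially a characteristic function, it remains one. In the plane, Danchin--Zhang \cite{DZ} and Gancedo--Garc\'ia-Ju\'arez \cite{GG} proved that the boundary of such a patch stays regular at all finite times. Building on the work of Kiselev--Park--Yao \cite{KPY} on smooth densities, Park \cite{P1} showed that this regularity can degenerate in infinite time. He considered two patches of opposite sign in $\R^2$ that are mirror images in the horizontal axis, and proved that their curvature and perimeter exceed $t^{1/6}$ along a sequence of times. The symmetry turns the axis into a floor on which the upper patch spreads. That paper is our starting point. With physical walls in place of the symmetry, we shall see that flattening is the fate of every patch, and that it is one consequence of a global stability theorem.

\subsection{Main results}
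Fix $h\in[0,1]$. The equilibrium density and the perturbation are
\[
\rho_h:=1_{\{y<h\}},\qquad \theta:=\rho-\rho_h .
\]
When $h=0$ the channel at rest contains only light fluid. If $0\le\rho\le1$, then $\theta$ has the sign of $y-h$, and the potential and kinetic energies
\[
E_P(t):=\int_\Omega\theta\,(y-h)=\int_\Omega|\theta|\,|y-h|,\qquad E_K(t):=\frac12\int_\Omega m|u|^2
\]
are nonnegative. Let $V$ be the space of divergence-free fields in $H^1_0(\Omega)$, with the norm $\|\nabla z\|_{2}$. We call $(\rho,u)$ a \emph{finite-energy weak solution} if it has the following properties.

\begin{enumerate}[label=\textbf{(A\arabic*)}]
\item\label{A1} $0\le\rho\le1$, the map $t\mapsto\rho(t)$ is weak-$*$ continuous on $[0,\infty)$, and $m$ is nonnegative and bounded.
\item\label{A2} $u\in L^2(0,\infty;V)$, and $E_P+E_K$ is essentially bounded on $(0,\infty)$.
\item\label{A3} For all $F\in C^1_c(\overline\Omega)$ and $z\in V$, in the sense of distributions in time,
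\begin{align}
\frac{d}{dt}\int_\Omega\rho F&=\int_\Omega\rho\,u\cdot\nabla F,\label{weak_rho}\\
\frac{d}{dt}\int_\Omega mu\cdot z&=\int_\Omega mu\otimes u:\nabla z-\nu\int_\Omega\nabla u:\nabla z-\int_\Omega\theta\,e\cdot z.\label{weak_u}
\end{align}
\end{enumerate}

Condition \ref{A2} is what the energy inequality provides. Such solutions are obtained from finite-energy data in the usual way, by exhausting $\Omega$ with bounded domains; see \cite[Chapter 2]{Li} for the construction and its compactness properties. We use neither uniqueness nor a local energy inequality.

\begin{theorem}\label{main}
Let $n\in\{1,2\}$ and $h\in[0,1]$. Every finite-energy weak solution satisfies
\[
\lim_{t\to\infty}\int_\Omega|\rho(t)-\rho_h|\,|y-h|\,dx\,dy=0 .
\]
In particular $\rho(t)\to\rho_h$ strongly in $L^2_xL^1_y$. If $E_P+E_K$ is nonincreasing, as it is for the two-dimensional Boussinesq system, then $E_P(t)+E_K(t)\to0$.
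\end{theorem}

The initial interface may be overturned, disconnected or merely measurable, and heavy fluid may touch the upper wall. The infinite length of the channel is essential, since in a periodic channel every horizontal layering is a steady state. The conclusion cannot be improved to convergence in $L^p(\Omega)$, because $\|\theta(t)\|_{L^p}$ is conserved when $h=0$.

The second theorem describes patches. The perimeter is taken in $\R^{n+1}$, and the inradius of a set is the radius of the largest ball that it contains up to a null set.

\begin{theorem}\label{patches}
Let $(\rho,u)$ be a finite-energy weak solution.
\begin{enumerate}[label=\textbf{(\alph*)}]
\item Let $0<a<1$, or let $a=1$ and $h=0$. Put $D_t:=\{\rho(t)=a\}$ and suppose that $0<|D_0|<\infty$. Then
\[
\lim_{t\to\infty}\Per(D_t)=\infty,\qquad\lim_{t\to\infty}\operatorname{inradius}(D_t)=0 .
\]
If $n=1$ and each $D_t$ is bounded by a simple closed $C^2$ curve, then the maximal curvature of $\partial D_t$ tends to infinity.
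\item Let $h=0$ and $\rho(0)=1_{D_0}$ with $M:=|D_0|\in(0,\infty)$. Then $\rho(t)=1_{D_t}$ and
\[
\limsup_{t\to\infty}\Big(\frac{M^3t}{\nu}\Big)^{-\frac1{3n+2}}\diam D_t\ge c_0,
\]
where $c_0>0$ is an absolute constant.
\end{enumerate}
\end{theorem}

The exponents $1/5$ and $1/8$ in (b), and the dependence on $M$ and $\nu$, are those that Huppert \cite{Hu} derived from lubrication theory for viscous gravity currents.

When $0<h<1$, the function
\[
H(x,t):=\int_0^1\theta(x,y,t)\,dy
\]
is the elevation of the interface if the interface is a graph, and it makes sense in general. Its large-scale behavior depends on the data only through the displaced volume.

\begin{theorem}\label{gauss}
Let $0<h<1$, and let $(\rho,u)$ be a finite-energy weak solution with $\theta(0)\in L^1(\Omega)$. Then, in the sense of tempered distributions,
\[
\lim_{t\to\infty}t^{n/2}H(\sqrt t\,x,t)=\Big(\int_\Omega\theta(0)\Big)\frac{e^{-|x|^2/4\kappa}}{(4\pi\kappa)^{n/2}},\qquad\kappa:=\frac{h^3(1-h)^3}{3\nu}.
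\]
\end{theorem}

Theorem~\ref{main} also limits the amount of energy that can remain trapped in a bounded container.

\begin{corollary}\label{tank}
Let $n=1$ and $m=1$. Fix data with $0\le\rho(0)\le1$ and $u(0)\in V$ such that $\theta(0)$ and $u(0)$ have bounded support. Let $E_\Lambda=E_P+E_K$ be the energy of a Leray solution with these data in the rectangle $(-\Lambda,\Lambda)\times(0,1)$ with no-slip boundary. For every $\eps>0$ there are $T$ and $\Lambda_0$ such that $E_\Lambda(t)\le\eps$ whenever $t\ge T$ and $\Lambda\ge\Lambda_0$.
\end{corollary}

We do not obtain a rate in Theorem~\ref{main}, nor an upper bound matching Theorem~\ref{patches}(b). The paper also leaves open the case of a continuous background stratification, in which a mixture can be neutrally buoyant, and the case of a single patch in the whole plane.

Here is the idea of the proof. Suppose that a fixed amount of fluid stayed on the wrong side of the interface. While it lies within horizontal distance $R$ of the origin, it causes dissipation at a rate $\gtrsim R^{-n-2}$, even if it is finely mixed. It must therefore leave every bounded region. A fixed amount of fluid, spread over a region of size $R$, needs dissipation $\gtrsim R^{n+2}/\tau$ to leave that region in time $\tau$. The total cost $\tau R^{-n-2}+R^{n+2}/\tau$ is bounded below independently of $R$ and $\tau$. At late times too little dissipation remains to pay it.

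Two things could defeat this argument. First, long waves on the interface carry energy away much faster than the fluid moves. We remove them by subtracting a quadratic correction from the localized energy. Second, heavy fluid might spread into an ever thinner film on the upper wall, where motion is cheap, and keep its potential energy. We exclude this with a Lyapunov functional that is logarithmically singular at the wall.

\section{Preliminaries}

In this section we record elementary consequences of \ref{A1}--\ref{A3}. Unless stated otherwise, $C$ may depend on the solution, on $\nu$ and on $h$, but not on time. We write $\|\cdot\|_p$ for the $L^p$ norm on $\Omega$ or on $\R^n$, and $w_h(x):=w(x,h)$. By weak continuity, $E_P(t)\le C$ for every $t\ge0$.

If $|f|\le1$ on $(0,1)$, then
\begin{equation}\label{bathtub}
\Big(\int_0^1|f|\,dy\Big)^2\le4\int_0^1|f|\,|y-h|\,dy,
\end{equation}
since for a given mass the right-hand side is smallest when $|f|$ is the characteristic function of an interval centered at $h$. As $H^1(\Omega)\subset L^2_xL^\infty_y$, it follows that
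\begin{equation}\label{theta_dual}
\|\theta\|_{L^2_xL^1_y}\le2E_P^{1/2},\qquad\int_\Omega|\theta|\,|F|\le C\|F\|_{H^1}.
\end{equation}
We set
\[
u^*(x):=\int_0^1|\partial_yu|\,dy,\qquad U(x,y):=\int_0^yv(x,y')\,dy'.
\]
The no-slip condition and the Poincar\'e and Sobolev inequalities give
\begin{equation}\label{velocity}
|u|,\,|U|\le u^*,\qquad w=-\divx U,\qquad\|u^*\|_2+\|U\|_{H^1}+\|u\|_{H^1}+\|u\|_4\le C\|\nabla u\|_2 .
\end{equation}

By \eqref{theta_dual} and density, \eqref{weak_rho} shows that $\theta\in H^1_{loc}([0,\infty);H^1(\Omega)')$ and that
\begin{equation}\label{transport}
\frac{d}{dt}\int_\Omega\theta F=\int_\Omega\rho\,u\cdot\nabla F=\int_\Omega\theta\,u\cdot\nabla F+\int_{\R^n}w_h\,F(\cdot,h)\,dx,\qquad F\in H^1(\Omega).
\end{equation}
Fix $\varphi_1\in C_c^\infty(\R^n)$ with $0\le\varphi_1\le1$ and $\varphi_1=1$ on the unit ball, and put $\varphi_R(x):=\varphi_1(x/R)$. Take $F=\varphi_R(x)\Phi(y)$ in \eqref{transport} and let $R\to\infty$. For $\Phi\in C^\infty([0,1])$ with $\Phi(h)=0$ this yields
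\begin{equation}\label{moment}
\frac{d}{dt}\int_\Omega\theta\,\Phi=\int_\Omega\theta\,w\,\Phi'.
\end{equation}

By \eqref{weak_u} and \eqref{velocity}, $mu$ belongs to $W^{1,1}_{loc}([0,\infty);V')$. Its continuous representative satisfies
\begin{equation}\label{momentum_bound}
|\langle mu(t),z\rangle|\le C\|z\|_2\qquad\text{for all }t\ge0,\ z\in V.
\end{equation}
Hence \eqref{weak_u} may be used, with the product rule, for test fields $z\in H^1_{loc}([0,\infty);V)$.

Let $S:V'\to V$ be the solution operator of the stationary Stokes problem, defined by $\nu\int_\Omega\nabla Sf:\nabla z=\langle f,z\rangle$ for $z\in V$. It is symmetric and commutes with horizontal translations. If $f\in L^2$, horizontal difference quotients show that $\nabla_xSf\in H^1_0$, with norm at most $C\|f\|_2$. Incompressibility expresses $\partial_y(e\cdot Sf)$ through $\nabla_xSf$. Therefore
\begin{equation}\label{stokes}
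e\cdot Sf\in H^2_0(\Omega),\qquad\|e\cdot Sf\|_{H^2}\le C\|f\|_2 .
\end{equation}

\section{Uniform in time estimates}

Define
\[
G(t):=\|\nabla u(t)\|_2^2+\|\theta(t)e\|_{V'}^2 .
\]
The second term measures the part of the buoyancy force that the pressure cannot balance. We prove in this section that $G$ is integrable and that potential energy does not accumulate at the walls. Both facts come from a family of weighted potential energies. The case $\phi=1$ of the first lemma is a lower-order counterpart of \cite[Lemma 3.1]{P1}, which rests on an identity of \cite{KPY}.

\begin{lemma}\label{weighted}
Let $\phi\in C^\infty([0,1])$ satisfy $|\phi|\le y^{-1}$ and $|\phi'|\le y^{-2}$. Put
\[
\Phi(y):=\int_h^y\phi,\qquad\cQ_\phi(t):=\int_\Omega\phi\,\theta\;e\cdot S(\theta e),\qquad N_\phi:=\sup_{t\ge0}\|\phi\,\theta(t)e\|_{V'}.
\]
Then, with $C$ independent of $\phi$,
\begin{equation}\label{weighted_est}
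\int_\Omega\theta(t)\Phi+\int_0^t\cQ_\phi\,ds\le\int_\Omega\theta(0)\Phi+C(1+N_\phi)\qquad\text{for all }t\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
Test \eqref{weak_u} with $z:=S(\phi\theta e)$, which lies in $H^1_{loc}([0,\infty);V)$ by \eqref{transport}. The definition of $S$ and \eqref{moment} give
\[
\nu\int_\Omega\nabla u:\nabla z=\int_\Omega\phi\,\theta w=\frac{d}{dt}\int_\Omega\theta\Phi .
\]
The symmetry of $S$ gives $\int_\Omega\theta\,e\cdot z=\cQ_\phi$. Thus
\begin{equation}\label{weighted_id}
\frac{d}{dt}\Big(\int_\Omega\theta\Phi+\langle mu,z\rangle\Big)+\cQ_\phi=\int_\Omega mu\otimes u:\nabla z+\int_\Omega mu\cdot z_t .
\end{equation}
Since $\|\nabla z\|_2\le N_\phi/\nu$, we have $|\langle mu,z\rangle|\le CN_\phi$. For the same reason, the first term on the right is at most $CN_\phi\|\nabla u\|_2^2$.

For the last term let $Y:=e\cdot S(mu)$. By the symmetry of $S$ and \eqref{transport},
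\[
\int_\Omega mu\cdot z_t=\langle\theta_t,\phi Y\rangle=\int_\Omega\rho\,u\cdot\nabla(\phi Y).
\]
Hardy's inequality and \eqref{stokes} give
\[
\|\nabla(\phi Y)\|_2\le\|y^{-1}\nabla Y\|_2+\|y^{-2}Y\|_2\le C\|Y\|_{H^2}\le C\|u\|_2 .
\]
The last term in \eqref{weighted_id} is therefore at most $C\|\nabla u\|_2^2$. We integrate in time and use \ref{A2}.
\end{proof}

For $\phi=1$ we have $\cQ_1=\nu^{-1}\|\theta e\|_{V'}^2$ and $\int\theta\Phi=E_P\ge0$. Consequently
\begin{equation}\label{G_integrable}
\int_0^\infty G(t)\,dt<\infty .
\end{equation}

For a general weight, $\cQ_\phi$ has no sign. It does have one for
\[
\phi_\eps(y):=\frac1{y+\eps},\qquad 0<\eps\le\tfrac12,
\]
and these weights are just singular enough to make the primitive unbounded as $\eps\to0$. Weighted positivity of the bilaplacian is a classical tool in boundary regularity, going back to Maz'ya \cite{Ma}. The instance that we need is elementary. Below, a hat denotes the unitary Fourier transform in $x$, and $L_k:=\partial_y^2-|k|^2$.

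\begin{lemma}\label{positivity}
We have $\cQ_{\phi_\eps}\ge0$. If moreover $\theta(t)\in L^2(\Omega)$, then for all $X\in C_c^\infty(\R^n;\R^n)$ and $\beta\in C_c^\infty(0,1)$,
\begin{equation}\label{coercive}
\Big|\int_\Omega\theta\,\beta\divx X\Big|^2\le\nu\,\cQ_{\phi_\eps}\int_{\R^n}|\widehat X(k)|^2\int_0^1\frac{|(y+\eps)L_k\beta-2\beta'|^2}{y+\eps}\,dy\,dk .
\end{equation}
\end{lemma}

\begin{proof}
The form $\cQ_{\phi_\eps}$ is continuous on $L^2_xL^1_y$, so by truncation in $x$ we may assume that $\theta\in L^2(\Omega)$. Let $W:=e\cdot S(\theta e)\in H^2_0(\Omega)$. Elimination of the pressure gives $\nu\Delta^2W=-\Delta_x\theta$. Hence, for almost every $k$,
\begin{equation}\label{beam}
\int_0^1\widehat\theta\,\overline\zeta\,dy=\frac{\nu}{|k|^2}\int_0^1L_k\widehat W\,\overline{L_k\zeta}\,dy\qquad\text{for all }\zeta\in H^2_0(0,1).
\end{equation}
Write $\widehat W=(y+\eps)g$. Then $g(k,\cdot)\in H^2_0(0,1)$ and $L_k\widehat W=(y+\eps)L_kg+2g'$. Moreover,
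\[
2\operatorname{Re}\int_0^1g'\,\overline{L_kg}\,dy=\Big[|g'|^2-|k|^2|g|^2\Big]_0^1=0 .
\]
Choosing $\zeta=g$ in \eqref{beam} and integrating in $k$, we obtain
\[
\cQ_{\phi_\eps}=\int_{\R^n}\frac{\nu}{|k|^2}\int_0^1(y+\eps)|L_kg|^2\,dy\,dk\ge0 .
\]
Next choose $\zeta=\beta$. Since $\int_0^1g'L_k\beta=-\int_0^1\beta'L_kg$, we find
\[
\int_0^1\widehat\theta\,\beta\,dy=\frac{\nu}{|k|^2}\int_0^1L_kg\,\big((y+\eps)L_k\beta-2\beta'\big)\,dy .
\]
Now \eqref{coercive} follows from Plancherel's theorem and the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{walls}
We have
\[
\lim_{\eps\to0}\ \sup_{t\ge0}\int_{\{y<\eps\}\cup\{y>1-\eps\}}|\theta(t)|\,|y-h|=0 .
\]
\end{lemma}

\begin{proof}
The reflection $(y,w,\rho,h)\mapsto(1-y,-w,1-\rho,1-h)$ preserves \ref{A1}--\ref{A3}, so it is enough to treat the lower wall. The primitive of $\phi_\eps$ is
\[
\Phi_\eps(y)=\log\frac{y+\eps}{h+\eps},
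\]
which has the sign of $y-h$. Lemmas~\ref{weighted} and~\ref{positivity} give
\begin{equation}\label{log_bound}
\int_\Omega|\theta(t)|\,|\Phi_\eps|\le\int_\Omega|\theta(0)|\,|\Phi_\eps|+C(1+N_{\phi_\eps}).
\end{equation}

Suppose first that $h>0$. On $\{y<h/2\}$ the $L^2$ norm of $\theta$ is at most $(2E_P/h)^{1/2}$. Using Hardy's inequality there and \eqref{theta_dual} elsewhere, we get $N_{\phi_\eps}\le C$. The functions $|\Phi_\eps|/\log(1/\eps)$ are bounded by $C|y-h|$ and tend to zero pointwise. By dominated convergence, the right-hand side of \eqref{log_bound} is $o(\log(1/\eps))$. On the other hand, $|\Phi_\eps|\ge\log(h/2\eps)$ for $y<\eps$. This proves the claim.

Now let $h=0$. For $z\in V$ we have $|z|\le\sqrt y\,\|\partial_yz\|_{L^2_y}$, and $\sqrt y\,\phi_\eps\le\eps^{-1/2}$. Hence $N_{\phi_\eps}\le C\eps^{-1/2}$ by \eqref{theta_dual}. The functions $\eps\Phi_\eps=\eps\log(1+y/\eps)$ are bounded by $y$ and tend to zero pointwise, and they are at least $y\log2$ for $y<\eps$. The claim follows on multiplying \eqref{log_bound} by $\eps$.
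\end{proof}

\section{Lemmas for the localized potential energy}

This section treats the energy away from the walls. It uses only the transport equation, the bounds on $\rho$ and $E_P$, and \eqref{G_integrable}.

Fix $\delta\in(0,1/2)$, with $\delta<\min\{h,1-h\}$ if $0<h<1$. Choose $\chi,\widetilde\chi\in C_c^\infty(0,1)$ with values in $[0,1]$ such that $\chi=1$ on $[\delta,1-\delta]$ and $\widetilde\chi=1$ on $\supp\chi$. Constants may now depend on these cutoffs. Put
\[
b(y):=(y-h)\chi(y).
\]
Then $b(h)=0$ and $b'(h)w_h=w_h$. When $h\in\{0,1\}$, the second identity holds because $w_h=0$. Let $J_s:=e^{s\Delta_x}$ and $J:=J_1$, and define
\[
\mu:=\theta\,(y-h)\widetilde\chi\ge0,\qquad q:=\int_0^1\mu\,dy,\qquad r:=\int_{\supp\chi}|\theta|\,dy,\qquad\xi:=\int_0^1\theta\,b'\,dy,\qquad\eta:=J\xi .
\]
Thus $q$ is a horizontal density of potential energy, and $\eta$ is a smoothed elevation of the interface. From \eqref{bathtub} and Jensen's inequality,
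\begin{equation}\label{pointwise}
r\le\min\{1,2\sqrt q\},\qquad|\xi|\le Cr,\qquad\eta^2\le CJq,\qquad\|q\|_1+\|\xi\|_2+\|\xi\|_\infty\le C .
\end{equation}

The quantity $G$ will be used through the following duality. Let $\Psi:\Omega\to\R^n$ vanish near the walls, with $\partial_y\Psi$ and $\divx\Psi$ in $H^1$. Then $(-\partial_y\Psi,\divx\Psi)\in V$, so that
\begin{equation}\label{duality}
\Big|\int_\Omega\theta\divx\Psi\Big|\le G^{1/2}\big(\|\partial_y\Psi\|_{H^1}+\|\divx\Psi\|_{H^1}\big).
\end{equation}
The next lemma is a variant of Nash's inequality \cite{Na}. The sign of $\mu$ is what makes it insensitive to fine-scale mixing.

\begin{lemma}\label{nash}
Let $\alpha:=\frac{n}{2(n+2)}$. For almost every $t$,
\begin{equation}\label{nash1}
\|\nabla_x\eta\|_2\le CG^{1/2},\qquad\|Jq\|_2\le CG^\alpha,
\end{equation}
and
\begin{equation}\label{nash2}
\int_\Omega\mu\,|F|\le CG^\alpha\|F\|_{H^1}\qquad\text{for all }F\in H^1(\Omega).
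\end{equation}
\end{lemma}

\begin{proof}
Let $f=\int_0^1\theta\beta\,dy$ with a fixed $\beta\in C_c^\infty(0,1)$. Taking $\Psi=\beta(y)X(x)$ with $X\in H^2(\R^n)$ in \eqref{duality}, we get
\begin{equation}\label{fourier}
\int_{\R^n}\frac{|k|^2}{(1+|k|^2)^2}|\widehat f|^2\,dk\le CG .
\end{equation}
With $f=\xi$ this gives the bound on $\nabla_x\eta$.

Since $0\le\mu\le1$, we have $\|q\|_2^2\le\|\mu\|_2^2\le E_P$. The remaining estimates are therefore immediate if $G\ge1$. If $G=0$, then $q=0$ by \eqref{fourier}, and hence $\mu=0$. So let $0<G<1$, and put $\lambda:=G^{1/(n+2)}$ and $s:=G^{1/2}$. We use $\|\widehat q\|_\infty\le C$ on $\{|k|\le\lambda\}$, and \eqref{fourier} with $f=q$ on $\{\lambda<|k|\le1\}$ and on $\{|k|>1\}$. This gives
\[
\|Jq\|_2^2\le\|J_sq\|_2^2\le C\big(\lambda^n+\lambda^{-2}G+s^{-1}G\big)\le CG^{2\alpha},
\]
where we used $2\alpha\le1/2$.

To prove \eqref{nash2} we may assume that $F\ge0$. Let $F^*(x):=\sup_yF(x,y)$, so that $\|F^*\|_2\le C\|F\|_{H^1}$. Both $\mu$ and the kernel of $J_s$ are nonnegative. Hence
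\[
\int_\Omega\mu F\le\int_{\R^n}q\,J_sF^*+\|\mu\|_2\|F-J_sF\|_2\le C\big(\|J_sq\|_2+s^{1/2}\big)\|F\|_{H^1}.
\]
Finally, $s^{1/2}=G^{1/4}\le G^\alpha$.
\end{proof}

For $R\ge1$ we introduce the localized potential energy and its wave part,
\[
A_R(t):=\int_\Omega\varphi_R\,\theta\,b,\qquad B_R(t):=\frac12\int_{\R^n}\varphi_R\,\eta^2\,dx .
\]
Both are nonnegative and bounded uniformly in $R$ and $t$. Each of them can change on the diffusive time scale $R^2$. The next lemma shows that, in the absence of appreciable dissipation, their difference changes only on the longer time scale $R^{n+2}$.

\begin{lemma}\label{local}
The functions $A_R$ and $B_R$ are locally absolutely continuous. With $C$ independent of $R\ge1$, for almost every $t$,
\begin{align}
|A_R'-B_R'|&\le C\big(G+R^{-n-2}\big),&A_R&\le C\big(R^{n+2}G\big)^{\alpha},\label{estA}\\
|B_R'|&\le C\big(G+R^{-2}\big),&B_R&\le C\big(R^2G\big)^{n/4}.\label{estB}
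\end{align}
\end{lemma}

\begin{proof}
Write $\varphi=\varphi_R$. The bound on $A_R$ is \eqref{nash2} with $F=\varphi$, because $(n+2)\alpha=n/2$. The H\"older and Gagliardo--Nirenberg inequalities and \eqref{nash1} give
\[
B_R\le CR^{n/2}\|\eta\|_4^2\le CR^{n/2}\|\eta\|_2^{2-n/2}\|\nabla_x\eta\|_2^{n/2}\le C(R^2G)^{n/4}.
\]

We turn to the derivatives. Call a term \emph{admissible} if its absolute value is at most $C(G+R^{-n-2})$. Since $\alpha+\frac12=\frac{n+1}{n+2}$ and $n\le2$, Young's inequality shows that
\[
G,\qquad R^{-1}G^{\alpha+\frac12},\qquad R^{-2}G^{\frac12}
\]
are admissible. We claim that $A_R'$ and $B_R'$ both differ by admissible terms from
\[
I:=\int_{\R^n}\varphi\,\eta\,Jw_h\,dx .
\]
This implies the lemma. Indeed, $Jw_h=-\divx JU(\cdot,h)$, and so
\[
|I|\le\|\nabla_x(\varphi\eta)\|_2\|u^*\|_2\le C(G+R^{-1}G^{1/2})\le C(G+R^{-2}).
\]

\smallskip
\emph{The derivative of $A_R$.} Since $b(h)=0$, \eqref{transport} gives
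\[
A_R'=\int_\Omega\theta b\,v\cdot\nabla_x\varphi+\int_\Omega\varphi\,\theta b'w .
\]
The first term is bounded by $CR^{-1}\int\mu|v|$, and is admissible by \eqref{nash2}. In the second term we split
\[
w=(1-J^2)w+J^2(w-w_h)+J^2w_h,
\]
and denote the three contributions by $I_1$, $I_2$ and $I_3$.

For $I_1$, write $(1-J^2)w=-\Delta_xF$ with $F:=\int_0^2J_sw\,ds$. The symbol of $\int_0^2J_s\,ds$ is at most $C(1+|k|^2)^{-1}$, and $\partial_y^2w=-\divx\partial_yv$. It follows that
\[
\|F\|_{H^2}+\|\nabla_xF\|_{H^2}\le C\|u\|_{H^1}\le CG^{1/2}.
\]
Moreover,
\[
\varphi\,b'\Delta_xF=\divx\Psi+b'F\Delta_x\varphi,\qquad\Psi:=b'(\varphi\nabla_xF-F\nabla_x\varphi),
\]
with $\|\Psi\|_{H^2}\le CG^{1/2}$. By \eqref{duality} and \eqref{theta_dual}, $|I_1|\le CG+CR^{-2}G^{1/2}$.

For $I_2$, write $J^2(w-w_h)=-\divx K$ with $K(x,y):=\int_h^yJ^2v\,dy'$. We have $\|K\|_{H^2}\le CG^{1/2}$ and $|K|\le|y-h|\,J^2u^*$, and
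\[
I_2=-\int_\Omega\theta\divx(\varphi b'K)+\int_\Omega\theta b'K\cdot\nabla_x\varphi .
\]
Since $|\theta b'|\,|y-h|\le C\mu$, \eqref{duality} and \eqref{nash2} give
\[
|I_2|\le CG+CR^{-1}\int_\Omega\mu\,J^2u^*\le CG+CR^{-1}G^{\alpha+\frac12}.
\]

Finally, $I_3=\int_{\R^n}J(\varphi\xi)\,Jw_h\,dx$. The kernel $\Gamma$ of $J$ satisfies $x\Gamma(x)=-2\nabla\Gamma(x)$. Taylor's formula for $\varphi$ therefore gives
\[
\big\|J(\varphi\xi)-\varphi\eta-2\nabla_x\varphi\cdot\nabla_x\eta\big\|_2\le CR^{-2}\|\xi\|_2 .
\]
By \eqref{nash1}, $|I_3-I|\le CG+CR^{-2}G^{1/2}$. This proves the claim for $A_R$.

\smallskip
\emph{The derivative of $B_R$.} For $f\in L^2(\R^n)$ we have $\int\eta f=\int_\Omega\theta\,b'Jf$ and $\|b'Jf\|_{H^1}\le C\|f\|_2$. Hence $\eta\in H^1_{loc}([0,\infty);L^2)$ by \eqref{transport}. The same identity, with $f=\varphi\eta$, gives
\[
B_R'=I+\int_\Omega\theta b'\,v\cdot\nabla_x\sigma+\int_\Omega\theta b''w\,\sigma,\qquad\sigma:=J(\varphi\eta).
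\]
By \eqref{pointwise}, $\|\sigma\|_{W^{2,\infty}}\le C$. Put $\Psi:=\sigma b''U$. Then
\[
\partial_y\Psi=\sigma(b'''U+b''v),\qquad\divx\Psi=b''U\cdot\nabla_x\sigma-b''w\,\sigma,
\]
and both have $H^1$ norm at most $CG^{1/2}$. From \eqref{duality} and \eqref{velocity} we conclude that
\[
|B_R'-I|\le CG+C\int_{\R^n}r\,u^*\,|\nabla_x\sigma|\,dx .
\]
Now $|\nabla_x\sigma|\le J|\nabla_x\eta|+CR^{-1}J|\eta|$. The first summand contributes at most $CG$, because $r\le1$. For the second, Jensen's inequality, \eqref{pointwise} and \eqref{nash1} give
\[
\int_{\R^n}r^2\,(J|\eta|)^2\le4\int_{\R^n}q\,J(\eta^2)=4\int_{\R^n}\eta^2Jq\le C\|Jq\|_2^2\le CG^{2\alpha}.
\]
Its contribution is thus at most $CR^{-1}G^{\alpha+\frac12}$. This proves the claim for $B_R$.
\end{proof}

In each of \eqref{estA} and \eqref{estB}, the same power of $R$ occurs in the two inequalities. This allows us to eliminate $R$.

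\begin{lemma}\label{ode}
Let $a,\lambda,C_0>0$. Let $Z\le C_0$ be locally absolutely continuous on $[0,\infty)$, and suppose that almost everywhere
\[
|Z'|\le C_0(G+\lambda),\qquad Z\le C_0(G/\lambda)^a .
\]
Then, with $C$ depending only on $C_0$ and $a$,
\[
Z(t)\le C\Big(\int_t^\infty G\,ds\Big)^{\frac a{1+a}}\qquad\text{for all }t\ge0 .
\]
\end{lemma}

\begin{proof}
Let $Z_+:=\max\{Z,0\}$. We have $Z_+^{1/a}\le C\min\{1,G/\lambda\}$, and hence
\[
\Big|\frac{d}{dt}Z_+^{1+1/a}\Big|\le CZ_+^{1/a}(G+\lambda)\le CG .
\]
By \eqref{G_integrable}, $Z_+^{1/a}$ is integrable, so $Z_+(t_j)\to0$ along some sequence $t_j\to\infty$. Integrate from $t$ to $t_j$ and let $j\to\infty$.
\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[\textup{\textbf{Proof of Theorem~\ref{main}}}]
Fix $\delta$ as in the previous section. By Lemma~\ref{local}, we may apply Lemma~\ref{ode} to $Z=A_R-B_R$ with $\lambda=R^{-n-2}$, and to $Z=B_R$ with $\lambda=R^{-2}$. The constants do not depend on $R$. Adding the two bounds and letting $R\to\infty$, we obtain
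\begin{equation}\label{interior}
\int_{\{\delta<y<1-\delta\}}|\theta(t)|\,|y-h|\le C_\delta\Big(\int_t^\infty G\,ds\Big)^{\frac{\alpha}{1+\alpha}}+C_\delta\Big(\int_t^\infty G\,ds\Big)^{\frac n{n+4}} .
\end{equation}
The right-hand side tends to zero by \eqref{G_integrable}. By Lemma~\ref{walls}, the rest of $E_P(t)$ is small uniformly in $t$ when $\delta$ is small. Hence $E_P(t)\to0$, and \eqref{theta_dual} gives the convergence in $L^2_xL^1_y$.

The kinetic energy is at most $C\|\nabla u\|_2^2$, so it is integrable in time. Thus $\liminf_{t\to\infty}(E_P+E_K)=0$, which gives the last assertion. When $n=1$ and $m=1$, the bound $\|u\|_4^2\le C\|u\|_2\|\nabla u\|_2$ shows that $u_t\in L^2_{loc}([0,\infty);V')$. Testing \eqref{weak_u} with $u$ and using \eqref{moment}, we then get
\begin{equation}\label{energy_eq}
(E_P+E_K)(t)+\nu\int_0^t\|\nabla u\|_2^2\,ds=(E_P+E_K)(0),
\end{equation}
so the energy is indeed nonincreasing in that case.
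\end{proof}

\begin{proof}[\textup{\textbf{Proof of Theorem~\ref{patches}, part (a)}}]
Extend $u$ by zero outside $\Omega$. By the theory of DiPerna--Lions \cite{DL}, a bounded solution of the transport equation with a divergence-free velocity in $L^2_tH^1_x$ is renormalized, and the measure of each of its level sets is conserved. Hence $|D_t|=|D_0|$. On $D_t$ the function $|\theta|$ is bounded below by a positive constant, so Theorem~\ref{main} gives
\[
P(t):=\int_{D_t}|y-h|\to0 .
\]

Let $l(x)$ be the length of the vertical section of $D_t$ over $x$. By \eqref{bathtub},
\[
|D_0|^2\le|\{l>0\}|\int_{\R^n}l^2\,dx\le4\,|\{l>0\}|\,P(t).
\]
Slicing in the vertical direction gives $\Per(D_t)\ge2|\{l>0\}|\ge|D_0|^2/(2P(t))$, which tends to infinity.

If $D_t$ contains a ball of radius $\varrho$, then $P(t)\ge c\varrho^{n+2}$. Hence the inradius tends to zero. As in \cite{P1}, the statement on curvature follows from the Pestov--Ionin theorem \cite{PI}: a simple closed $C^2$ plane curve whose curvature is at most $\varkappa$ in absolute value encloses a disk of radius $1/\varkappa$.
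\end{proof}

\begin{proof}[\textup{\textbf{Proof of Theorem~\ref{patches}, part (b)}}]
As above, $\theta(t)=\rho(t)=1_{D_t}$ and $|D_t|=M$. Put $N:=3n+2$, and suppose that for some $\lambda>0$ and all large $t$,
\[
\diam D_t\le R(t):=\lambda\,(M^3t/\nu)^{1/N}.
\]
We must bound $\lambda$ from below. In this proof $C_1,C_2,c_1$ are absolute constants.

The set $D_t$ lies in a cylinder $\{|x-x_t|\le R(t)\}$, whose base has measure at most $4R^n$. Let $\ell(t):=M/(32R(t)^n)$. The part of $D_t$ below height $2\ell$ then has measure at most $M/4$. By Theorem~\ref{main} there is $T_0$ such that for $t\ge T_0$ the part above height $1/2$ also has measure at most $M/4$. We may assume that $R\ge1$ and $\ell\le1/8$ for these times.

For $t\ge T_0$ choose $\beta\in C_c^\infty(\ell,3/4)$ with $0\le\beta\le1$ and $\beta=1$ on $[2\ell,1/2]$. We can arrange that, for $j=1,2$, the derivative $\beta^{(j)}$ is $O(\ell^{-j})$ on $[\ell,2\ell]$ and $O(1)$ elsewhere. Following the perimeter estimate in \cite{P1}, we use a test field that is linear on the patch:
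\[
X(x):=\tfrac1n\,(x-x_t)\,\varphi_R(x-x_t).
\]
Then $\int_\Omega\theta\beta\divx X=\int_{D_t}\beta\ge M/2$. For $\eps\le\ell$, the inner integral in \eqref{coercive} is at most $C_1(\ell^{-2}+|k|^4)$. Therefore $M^2/4\le C_2\,\nu\,\cQ_{\phi_\eps}R^{n+2}\ell^{-2}$, that is,
\begin{equation}\label{huppert}
\cQ_{\phi_\eps}(t)\ge c_1\frac{M^4}{\nu R(t)^N}=\frac{c_1M}{\lambda^Nt}\qquad\text{if }t\ge T_0\text{ and }\eps\le\ell(t).
\end{equation}

Given $T>T_0$, take $\eps=\ell(T)$. Hardy's inequality gives $N_{\phi_\eps}\le2M^{1/2}$. Also $0\le\Phi_\eps\le\log(1+1/\eps)$, and $\cQ_{\phi_\eps}\ge0$ at all times. Thus \eqref{weighted_est} and \eqref{huppert} give
\[
\frac{c_1M}{\lambda^N}\log\frac T{T_0}\le M\log\Big(1+\frac1{\ell(T)}\Big)+C=\frac{nM}{N}\log T+O(1).
\]
Letting $T\to\infty$, we conclude that $\lambda^N\ge c_1N/n$.
\end{proof}

\begin{proof}[\textup{\textbf{Proof of Theorem~\ref{gauss}}}]
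Let $\gamma\in H^2_0(0,1)$ solve $\nu\gamma''''=\delta_h$. It is piecewise cubic, and $\gamma(h)=h^3(1-h)^3/(3\nu)=\kappa$. Fix a Schwartz function $\zeta_0$ on $\R^n$ and a time $t\ge1$. For $0\le s\le t$ put
\[
\zeta(\cdot,s):=J_{\kappa(t-s)}\big[\zeta_0(\cdot/\sqrt t)\big],\qquad z:=(-\gamma'\nabla_x\zeta,\ \gamma\Delta_x\zeta)\in V .
\]
Then $\zeta_s=-\kappa\Delta_x\zeta$. Since $n\le2$,
\begin{equation}\label{zeta}
\|\nabla_x^j\zeta\|_\infty\le C_jt^{-j/2},\qquad\|\nabla_x^j\zeta\|_2\le C_jt^{(1-j)/2}.
\end{equation}

The function $g(y):=\int_{\R^n}w\zeta\,dx=\int_{\R^n}U\cdot\nabla_x\zeta\,dx$ belongs to $H^2_0(0,1)$. Every entry of $\nabla z$ other than $-\gamma''\nabla_x\zeta$ contains at least two derivatives of $\zeta$. Hence
\[
\nu\int_\Omega\nabla u:\nabla z=-\nu\int_0^1g''\gamma''\,dy+O(t^{-1/2}G^{1/2})=-\int_{\R^n}w_h\zeta\,dx+O(t^{-1/2}G^{1/2}).
\]
We subtract \eqref{weak_u}, tested with $z$, from \eqref{transport}, tested with $\zeta$. The terms containing $w_h$ cancel, and we obtain
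\begin{align*}
\frac{d}{ds}\Big(\int_{\R^n}H\zeta-\langle mu,z\rangle\Big)&=\int_\Omega\theta\,(\gamma-\kappa)\Delta_x\zeta+\int_\Omega\theta\,v\cdot\nabla_x\zeta\\
&\quad-\int_\Omega mu\cdot z_s-\int_\Omega mu\otimes u:\nabla z+O(t^{-1/2}G^{1/2}).
\end{align*}
Since $|\gamma-\kappa|\le C|y-h|$, \eqref{theta_dual} and \eqref{zeta} bound the right-hand side in absolute value by
\[
Ct^{-1}E_P(s)+Ct^{-1/2}\big(G(s)^{1/2}+G(s)\big).
\]
The integral of this bound over $[0,t]$ tends to zero as $t\to\infty$. For the first term this follows from Theorem~\ref{main}. For the second it follows from \eqref{G_integrable}, which implies $\int_0^tG^{1/2}\,ds=o(\sqrt t)$.

It remains to treat the endpoints. As $t\to\infty$, the field $z(0)$ stays bounded in $L^2$ and tends to zero uniformly. It therefore tends to zero weakly in $L^2$, and $\langle mu(0),z(0)\rangle\to0$ by \eqref{momentum_bound}. Next choose $t'\in[t-1,t]$, outside the exceptional null set of times, with $G(t')\le\int_{t-1}^tG\,ds$. Then $|\langle mu(t'),z(t')\rangle|\le CG(t')^{1/2}\to0$. Finally, \eqref{transport} and \eqref{zeta} give
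\[
\Big|\frac{d}{ds}\int_{\R^n}H\zeta\Big|\le C\big(t^{-1/2}+G^{1/2}\big),
\]
so $\int H\zeta$ changes by $o(1)$ between $t'$ and $t$. Altogether,
\[
\int_{\R^n}H(x,t)\,\zeta_0(x/\sqrt t)\,dx=\int_{\R^n}H(x,0)\,(J_\kappa\zeta_0)(x/\sqrt t)\,dx+o(1).
\]
The right-hand side converges to $(J_\kappa\zeta_0)(0)\int_\Omega\theta(0)$, which is the assertion.
\end{proof}

\begin{proof}[\textup{\textbf{Proof of Corollary~\ref{tank}}}]
For large $\Lambda$ the initial energy $E_0$ does not depend on $\Lambda$. If the assertion fails, there are solutions $(\rho_j,u_j)$, with $\Lambda_j\to\infty$, and times $t_j\to\infty$ such that $E_{\Lambda_j}(t_j)>\eps$. By the energy inequality,
\[
\nu\int_0^{t_j}\|\nabla u_j\|_2^2\,ds\le E_0-\eps .
\]

Extend these solutions by $(\rho_h,0)$ to $\Omega$. The velocities are bounded in $L^\infty_tL^2\cap L^2_tV$, and their pairings with compactly supported solenoidal fields are equicontinuous in time. Such fields are dense in $V$, as one sees by cutting off the stream function. By the usual compactness argument, a subsequence of $u_j$ converges strongly in $L^2_{loc}$, and $\rho_j(t)$ converges weakly-$*$ for each $t$. The limit $(\rho,u)$ is a finite-energy weak solution in $\Omega$ with the given data, and by lower semicontinuity
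\[
\nu\int_0^\infty\|\nabla u\|_2^2\,ds\le E_0-\eps .
\]
But \eqref{energy_eq} and Theorem~\ref{main} show that the left-hand side equals $E_0$. This is a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AJ} M.~S. Ayd\i n and P.~C. Jayanti. Fractional regularity, global persistence, and asymptotic properties of the Boussinesq equations on bounded domains. arXiv:2403.12509.

\bibitem{AKZ} M.~S. Ayd\i n, I.~Kukavica, and M.~Ziane. On asymptotic properties of the Boussinesq equations. arXiv:2304.00481.

\bibitem{BN} J.~T. Beale and T.~Nishida. Large-time behavior of viscous surface waves. In \emph{Recent Topics in Nonlinear PDE II}, North-Holland Math. Stud. 128, pages 1--14, 1985.

\bibitem{Ch} D.~Chae. Global regularity for the 2D Boussinesq equations with partial viscosity terms. \emph{Adv. Math.}, 203:497--513, 2006.

\bibitem{DGL} A.-L. Dalibard, J.~Guillod, and A.~Leblond. Long-time behavior of the Stokes-transport system in a channel. arXiv preprint, 2023.

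\bibitem{DM} R.~Danchin and P.~B. Mucha. The incompressible Navier--Stokes equations in vacuum. \emph{Comm. Pure Appl. Math.}, 72:1351--1385, 2019.

\bibitem{DZ} R.~Danchin and X.~Zhang. Global persistence of geometrical structures for the Boussinesq equation with no diffusion. \emph{Comm. Partial Differential Equations}, 42:68--99, 2017.

\bibitem{DL} R.~J. DiPerna and P.-L. Lions. Ordinary differential equations, transport theory and Sobolev spaces. \emph{Invent. Math.}, 98:511--547, 1989.

\bibitem{DWZZ} C.~R. Doering, J.~Wu, K.~Zhao, and X.~Zheng. Long time behavior of the two-dimensional Boussinesq equations without buoyancy diffusion. \emph{Phys. D}, 376/377:144--159, 2018.

\bibitem{GG} F.~Gancedo and E.~Garc\'ia-Ju\'arez. Global regularity for 2D Boussinesq temperature patches with no diffusion. \emph{Ann. PDE}, 3, Paper No.~14, 2017.

\bibitem{GGS} F.~Gancedo, R.~Granero-Belinch\'on, and E.~Salguero. Long time interface dynamics for gravity Stokes flow. arXiv preprint, 2022.

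\bibitem{GT} Y.~Guo and I.~Tice. Decay of viscous surface waves without surface tension in horizontally infinite domains. \emph{Anal. PDE}, 6:1429--1533, 2013.

\bibitem{HL} T.~Y. Hou and C.~Li. Global well-posedness of the viscous Boussinesq equations. \emph{Discrete Contin. Dyn. Syst.}, 12:1--12, 2005.

\bibitem{Hu} H.~E. Huppert. The propagation of two-dimensional and axisymmetric viscous gravity currents over a rigid horizontal surface. \emph{J. Fluid Mech.}, 121:43--58, 1982.

\bibitem{JW} S.~Jiang and Q.~Wang. Relaxation to hydrostatic equilibria for two-dimensional inhomogeneous incompressible viscous flows under a conservative force. arXiv:2512.19281.

\bibitem{KPY} A.~Kiselev, J.~Park, and Y.~Yao. Small scale formation for the 2D Boussinesq equation. arXiv preprint, 2022.

\bibitem{KMZ} I.~Kukavica, D.~Massatt, and M.~Ziane. Asymptotic properties of the Boussinesq equations with Dirichlet boundary conditions. arXiv:2109.14672.

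\bibitem{Li} P.-L. Lions. \emph{Mathematical Topics in Fluid Mechanics. Vol.~1: Incompressible Models}. Oxford University Press, 1996.

\bibitem{Ma} V.~G. Maz'ya. Behaviour of solutions to the Dirichlet problem for the biharmonic operator at a boundary point. In \emph{Equadiff IV}, Lecture Notes in Math. 703, pages 250--262. Springer, 1979.

\bibitem{Na} J.~Nash. Continuity of solutions of parabolic and elliptic equations. \emph{Amer. J. Math.}, 80:931--954, 1958.

\bibitem{P1} J.~Park. Growth of curvature and perimeter of temperature patches in the 2D Boussinesq equations. arXiv:2309.11232.

\bibitem{P2} J.~Park. Long time stability and instability in the two-dimensional Boussinesq system with kinematic viscosity. arXiv:2404.00985.

\bibitem{PI} G.~Pestov and V.~Ionin. On the largest possible circle imbedded in a given closed curve. \emph{Dokl. Akad. Nauk SSSR}, 127:1170--1172, 1959.

\bibitem{WTK} Y.~Wang, I.~Tice, and C.~Kim. The viscous surface-internal wave problem: global well-posedness and decay. \emph{Arch. Ration. Mech. Anal.}, 212:1--92, 2014.

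\end{thebibliography}

\end{document}
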